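\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemm}{Lemma}[section]
\newcommand{\E}{\mathbb E\,}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{{\cal D}}
\newcommand{\U}{{\cal U}}
\newcommand{\1}{{\bf 1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\qed}{\hfill$\square$\medskip}

\begin{document}

\title{\bf The jamming limit of random sequential packing in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Equal balls arrive at uniform random positions in a large cube in $\R^d$, and each is kept if it misses those kept earlier, until no room remains. We show that the fraction of space finally occupied is $2^{-d}(\frac12 d\log d+d\log\log d+O(d))$. The main assertion is the upper bound, which improves the known ones by an exponential factor. The proof uses a Bochner inequality while the available set is well spread, and a decoupling of its isolated holes from then until saturation.
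\end{abstract}

\section{Main results}

Let balls of unit diameter arrive one by one, with centers independent and uniform in a cube $Q_\lambda\subset\R^d$ of volume $\lambda$. A ball is {\em accepted} if it overlaps no ball accepted before it. This is {\em random sequential adsorption} (RSA) with infinite input. Write $N_\lambda$ for the final number of accepted balls. Penrose \cite{Pe} proved that $\lambda^{-1}\E N_\lambda$ converges as $\lambda\to\infty$. Schreiber, Penrose and Yukich \cite{SPY} gave a rate of convergence and showed that the fluctuations of $N_\lambda$ are Gaussian. Multiplying the limit by the volume of one ball gives the {\em jamming limit} $\theta_d$, the fraction of space occupied at saturation.

These theorems do not say how large $\theta_d$ is. R\'enyi \cite{Re} computed $\theta_1\approx0.748$, and there are precise simulations for $d\le8$ \cite{ZT}. The behavior for large $d$ has been a matter of conjecture. Torquato, Uche and Stillinger \cite{TUS} proposed the order $d2^{-d}$, and Torquato \cite{To} later proposed $d\log d\,2^{-d}$. Zhang and Torquato \cite{ZT} found that the data fit $d^22^{-d}$ about equally well.

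On the rigorous side, Campos, Jenssen, Michelen and Sahasrabudhe \cite{CJMS} constructed packings of density $(\frac12-o(1))d\log d\,2^{-d}$ by a regularized random greedy procedure, stopped before saturation. As noted in \cite{IZ}, this leaves $\theta_d$ undetermined. The only upper bounds on $\theta_d$ known to us are those valid for all packings, such as \cite{KL}, and they exceed $2^{-d}$ by an exponential factor. We find the first two terms of the asymptotics.

\begin{theo}\label{main}
As $d\to\infty$,
$$2^d\theta_d=\tfrac12\,d\log d+d\log\log d+O(d).$$
\end{theo}

The proof also describes the kinetics. Let $\theta_d(\tau)$ be the limiting occupied fraction for Poisson input with on average $\tau$ centers in each ball of unit radius.

\begin{theo}\label{kin}
As $d\to\infty$, we have $2^d\theta_d(\tau)=\log(1+\tau)+o(1)$ uniformly for $\log(1+\tau)\le\frac12d\log d-10\,d\log\log d$. Also $2^d(\theta_d-\theta_d(d^{7d}))\to0$.
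\end{theo}

{\bf Remarks.}

1. {\em Coverings.} Doubling the radii in a saturated packing gives a covering, of density $2^d\theta_d$. We show that RSA jams at the density at which a Poisson process of such balls stops leaving holes. Poisson coverings are studied in \cite{Ja,BG}. The leading term is also that of Dumer's covering bound \cite{Du}.

2. {\em Lattices.} The suggestion in \cite{TUS,ZT} that disordered packings may overtake lattices drew on the apparent scaling of RSA. By Theorem \ref{main} and Klartag's bound $cd^22^{-d}$ \cite{Kl}, RSA itself falls behind the best lattices by a factor of at least $cd/\log d$.

3. {\em Method.} An upper bound requires following the process to its end, since we know no static argument preventing the remaining room from holding an exponentially denser packing. Section \ref{early} treats the period in which the acceptance intensity is nearly uniform. After that, acceptances come from a few small holes at a time, and the intensity is not concentrated. Section \ref{late} shows that distinct holes nevertheless see almost independent Poisson surroundings. Section \ref{final} closes an induction linking the two periods.

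4. {\em Sources of the ideas.} Bochner identities for jump processes appear in \cite{BCDP}, and are combined with positive definiteness for Gibbs point processes in \cite{KKO,GJ}. We use one for an irreversible process. Lemma \ref{depth} adapts an argument of Fischer and Noever \cite{FN}. Counting holes by their corners goes back at least to \cite{Ja}. Our trails refine the causal chains of \cite{PY,SPY}, and Section \ref{late} combines Lindeberg replacement with a bootstrap in the spirit of the lace expansion.

\section{Terminology, auxiliary results}\label{aux}

Throughout, $d$ is large and $c,C$ are positive absolute constants. Write $B(x,R)$ for the open ball and $B(x)=B(x,1)$. Volume $|\cdot|$, and with it $dx$, is normalized so that $|B(x)|=1$. A point $x$ {\em covers} the points of $B(x)$. Set
\begin{gather*}
L=\log d,\quad \Delta=d\log L,\quad \rho^*=\tfrac12dL+\Delta,\\
s_0=\tfrac12dL-15\Delta,\quad s_1=s_0+5\Delta,\quad t_0=e^{s_0},\\
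r_0=d^{-1/2}L^{-0.9},\quad r_1=100\sqrt{L/d},\quad r_2=d^{-0.1},\quad r_3=d^{-0.3},\quad \iota=d^{-5},\\
\eta=e^{-d/400},\quad \vartheta=L^{-1.7},\quad \delta=L^{-0.01},\quad \ell=d^{0.4},\quad k_*=\lceil\sqrt d\,L^{0.7}\rceil .
\end{gather*}
Divide the time after $t_0$ into {\em bins} of logarithmic lengths $\min(2^ie^{-d},d^{-10})$, $i\ge0$. Their endpoints are the {\em grid times}. Group the bins into {\em windows} $(w_j,w_{j+1}]$, $j\geq0$, with $w_0=t_0$ and $\ell\le\log(w_{j+1}/w_j)\le\ell+1$. Let $T$ be the first $w_j$ exceeding $d^{6d}$.

We work on a torus of side $T^2$. Centers arrive as a unit rate Poisson process in space-time, starting at time $1$. Let $X_t$ be the set accepted by time $t$, let $A_t$ be the set it leaves uncovered, and let $\rho(t)=\int_1^tP[0\in A_u]\,du$ be its intensity. Put $\rho_0=\rho(t_0)$, and write $\rho(I)$ for the increment over an interval $I$. Since $\rho$ is concave, $\rho(I)\le3d^{-10}\rho(t)$ for the bin $I$ starting at $t$. For a finite set $J$,
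\begin{equation}\label{haz}
\1\{J\subset A_t\}\exp\int_1^t\Big|A_u\cap\bigcup_{x\in J}B(x)\Big|\,du
\end{equation}
is a martingale. It is a supermartingale if further balls are inserted at fixed times.

Union bounds over continuous parameters are taken over nets of mesh $e^{-d^5}$. To {\em round} a configuration is to move its points to such a net. For the volume integrals and expected counts below, the resulting errors are $o(e^{-d^4})$, and we absorb them without comment. We use the Mecke and perturbation formulas for Poisson processes \cite[Chapters 4, 19]{LP}.

For a unit vector $e$ and $\alpha\geq 0$ we have the standard bounds
\begin{gather}
|\{w\in B(0,R):\langle w,e\rangle\ge\alpha R\}|\le R^de^{-d\alpha^2/2},\label{cap}\\
|B(x,R)\cap B(y,R)|\le R^de^{-d\|x-y\|^2/8R^2},\quad |B(x)\setminus B(y)|\ge c\min(1,\sqrt d\|x-y\|).\label{lens}
\end{gather}
If $\|x-y\|\le r_0$, $1-1/d\le R\le1$ and $u\ge1$, then (\ref{cap}) gives
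\begin{equation}\label{lune}
|B(x,R)\setminus B(y,R+u/d)|\le\exp(-u^2L^{1.8}/8).
\end{equation}
Taking $u=1+\frac12\vartheta\log N$ shows, for $x_1,\dots,x_N$ within $r_0$ of one point, that
\begin{equation}\label{union}
|B(x_1)\cup\dots\cup B(x_N)|\le4N^{\vartheta/2}.
\end{equation}

Let $\Pi_\rho$ be a Poisson process of intensity $\rho$, and let $V_R$ be the set of points at distance at least $R$ from it. Tile the torus by {\em small cubes} of side $(1+o(1))/(dL)$. There are $e^{\rho^*+O(d)}$ of them per unit volume.

\begin{lemm}\label{cubes}
For $\rho\le dL$, $R\le1+20\iota$ and small cubes $K_1,\dots,K_k$, the probability that each $K_i$ meets $V_R$ is at most $C^{dk}\exp(-\rho\min_{x_i\in K_i}|\bigcup_iB(x_i,R)|)$.
\end{lemm}
{\em Proof.} Take an extreme point $x_1$ of the convex hull of $V_R\cap K_1$. If it is interior to a $j$-dimensional face of $K_1$, it lies on $j$ of the spheres; otherwise a short segment through $x_1$, tangent to the spheres containing it, would lie in $V_R\cap K_1$. Delete these $j$ balls, choose $x_2$ likewise, and so on. This gives disjoint tuples of spheres through $x_1,\dots,x_k$, and no other ball covers these points. By the area formula, the mean number of intersection points of $j$ spheres in a given $j$-face is at most $(2d)^j/j!\le C^d$. There are $3^d$ faces, and the Mecke formula gives the result. \qed

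A {\em hole} of a closed set $V$ is a nonempty subset of diameter at most $r_0$, at distance more than $r_2$ from the rest of $V$. Call $x\in V$ {\em rough} if there are $x',x''\in V$ with $\|x-x'\|\le r_0$ and $r_0/2<\|x'-x''\|\le2r_2$. A {\em rough cube} is a small cube containing a rough point. Every point which is not rough lies in a hole, and still does after dilation by a factor in $[\frac12,2]$. Enlarging $V$ preserves roughness. Hence, up to an error bounded by the number of rough cubes, the number of holes of at least a given volume is increasing in $V$ and compatible with such dilations. Let $n_\rho(R,v)$ be the intensity of holes of $V_R$ of volume at least $v$, and let $n_\rho=n_\rho(1,0)$.

\begin{lemm}\label{holes}
Let $s_0-d\le\rho\le\rho^*+\Delta$ and $1-3/(dL^2)\le R\le1+20\iota$.

(a) The intensity of rough cubes is at most $\exp(-cdL^{0.1})$.

(b) A given ball of radius $4r_2$ contains $d^{30}$ points of $V_R$ at mutual distances at least $r_1$ with probability at most $e^{-d^{31}}$.

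(c) $n_\rho=\exp(\rho^*-\rho+O(d))$.

(d) If $|R-1|\le20\iota$, then $n_\rho(R,0)=(1+O(d^{-2}))n_\rho+O(e^{-d})$.

(e) $n_{\rho+d/L}\le2n_\rho(1+\iota,v_1)+e^{-d}$, where $v_1=\frac12e^{-dL/2-3\Delta}$.
\end{lemm}
{\em Proof.} For (a), apply Lemma \ref{cubes} and (\ref{lens}) to the cubes of $x'$ and $x''$. Pairs within distance $r_1$ contribute at most $\exp(C\Delta-cs_0L^{-0.9})$, and the others at most $e^{C\Delta}r_2^d$. For (b), Lemma \ref{cubes} gives the bound $(e^{C\Delta}r_2^d)^k$ with $k=d^{30}$.

The upper bound in (c) is the case $k=1$ of Lemma \ref{cubes}. By (a), the origin lies in a hole with probability at least $e^{-\rho}/2$. By Cauchy--Schwarz and (\ref{lens}),
$$\tfrac14e^{-2\rho}\le n_\rho\int_{\|x\|\le r_0}P[0,x\in V_1]\,dx\le n_\rho\,e^{-\rho}\,d!\,(c\rho\sqrt d)^{-d},$$
which gives the lower bound. For (d), scale the radius to $1$. This changes $\rho$ by $O(d^{-2})$, and $e^{-x}n_\rho\le n_{\rho+x}\le n_\rho+e^{-d}$ for $x\ge0$.

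For (e), start from $\Pi_{\rho+d/L}$. Outside an event of negligible probability, every ball $B(x,1+h/d)$ with $1\le h\le d$ contains at most $d^4e^h$ points. Let $x\in V_1$, let $x'$ be uniform in $B(x,d^{-1/2}L^{-3})$, and put $R'=1-1/(dL^2)$. By (\ref{cap}), a point at distance $1+h/d$ from $x$ is within $R'$ of $x'$ with probability at most $\exp(-L^6(h+L^{-2})^2/2)$. Thus $V_{R'}$ contains half of this small ball. Now dilate by $(1+\iota)/R'$ and thin to intensity $\rho$. \qed

An arrival in the window $(w_j,w_{j+1}]$ is {\em active} if it lies in $A_{w_j}$. Two active arrivals of one window are neighbors if they cover each other. In each of $k_*$ rounds, mark an active arrival {\em in} if all its earlier neighbors are already marked {\em out}, and mark it {\em out} if one of them is already marked {\em in}. Those left unmarked are {\em undecided}. Marks agree with acceptance and rejection, and a mark depends only on earlier active arrivals within graph distance $k_*$.

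\begin{lemm}\label{depth}
The intensity of undecided arrivals in any window is at most $e^{-ck_*}$.
\end{lemm}
{\em Proof.} By (\ref{haz}), all degrees are at most $e^{2\ell}$ outside a negligible event. Continue the rounds indefinitely. Starting from an undecided arrival, pass from each accepted arrival to its last marked earlier neighbor, and from each rejected one to the first accepted arrival covering it. Each step loses at most one round. So it suffices to count paths $v_1,x_1,\dots,v_k,x_k,v_{k+1}$ with $k=\lfloor k_*/3\rfloor$ and increasing times, in which $v_i$ is accepted and $x_i$ is uncovered until $v_i$ arrives.

Fix $v$ and a time interval of length $h$. Let $A'$ be the uncovered set at its end, and put $\alpha=|A'\cap B(v)|$ and $\gamma(x)=|A'\cap B(x)\setminus B(v)|$. By (\ref{haz}) applied to $\{v,x\}$, the conditional probability that $v$ becomes covered during the interval is at least
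$$\E\1\{v\in A'\}\int_{A'\cap B(v)}\int_0^he^{u(\alpha+\gamma(x))}\,du\,dx .$$
Adding $P[v\in A']$ to this gives at most $1$. The inner integral is at least $he^{h(\alpha+\gamma)/2}$, and $\frac52y\le e^{(x+y)/2}+1/x$ for $x>0$, $y\ge0$. Therefore
\begin{equation}\label{pair}
\E\1\{v\in A'\}\int_{A'\cap B(v)}\gamma(x)\,dx\le0.4\,h^{-2}.
\end{equation}

Cover the window by $N=O(\ell)$ intervals $H_m$ whose endpoints have ratio $1.05$, and suppose $k_m$ of $v_1,\dots,v_k$ arrive in $H_m$. Assign to these, in order, $k_m$ equal parts of the preceding interval $H_{m-1}$. Apply the Mecke formula, and integrate out the positions $(x_i,v_{i+1})$ for $i=k,\dots,1$, using (\ref{pair}) on the part assigned to $v_i$. The $2k_m-1$ ordered times from the first to the last $v_i$ in $H_m$ have measure $|H_m|^{2k_m-1}/(2k_m-1)!$. The remaining times, and the factor $P[v_1\in A_{w_j/2}]\le Cd^2/w_j$ supplied by (\ref{H1}) below, contribute after telescoping a factor $e^{C\ell}$. The total is at most
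$$e^{C\ell}\prod_{m:\,k_m>0}\frac{(0.4\cdot1.05^2\,k_m^2)^{k_m}}{(2k_m-1)!}\le e^{C\ell}(2k)^N\,0.82^k .$$
There are at most $(k+1)^N$ choices of the $k_m$, and $\ell\log k=o(k)$. \qed

This proof used $\rho(w_j)\le d^2$. We apply Lemma \ref{depth} to window $j$ only after that bound has been established.

\section{Concentration in the early period}\label{early}

Here we use the time $s=\log t$. Points are then accepted with intensity $a=a_s=e^s\1_{A_{e^s}}$. Write $a(g)=\int ag$ and $\varphi(s)=\E a_s(0)$. A {\em state} is a time together with a configuration.

\begin{lemm}\label{spec}
There is an even function $g_0$ with $0\le g_0\le L^{6d}$ and $\int g_0\le L^{-2}$ such that $\langle f,\1_{B(0)}*f\rangle\ge-\langle|f|,g_0*|f|\rangle$ for all square integrable $f$.
\end{lemm}
{\em Proof.} Put $u=d(\|x\|^2-1)/2$, so that $\1_{B(0)}=e^{-u}h(u)$ with $h(u)=e^u\1\{u<0\}$. Let $\tilde h$ be the convolution of $h$ with the Fej\'er kernel with spectrum in $[-Y,Y]$, where $Y=L^5$. Let $\tilde B=e^{-u}\tilde h(u)$. The image of the measure $e^{-u}dx$ under $u$ has bounded density. Hence $\|\1_{B(0)}-\tilde B\|_1\le C(\log Y)/Y$.

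A coordinate of a uniform point of $B(0)$ is within $C/d$ of a Gaussian in total variation, so the Fourier transform of $\1_{B(0)}$ is at least $-C/d$. That of $\tilde B$ is therefore at least $-C(\log Y)/Y$. Writing $\tilde B$ as a mixture of complex Gaussians bounds the modulus of its transform at $k$ by
$$C\sqrt d\int_{-Y}^Y(1+y^2)^{-d/4}e^{-\|k\|^2/(2d(1+y^2))}\,dy\le Ce^{-\|k\|^2/(2d(1+Y^2))}.$$
By the geometric mean of these two bounds, its negative part is at most $L^{-2}\widehat G/2$, where $G$ is the Gaussian density with variance $1/(2d(1+Y^2))$ in each coordinate. Take $g_0=|\1_{B(0)}-\tilde B|+L^{-2}G/2$, periodized. \qed

A state satisfies $\U(x)$ if $a(g)\le(1+x)(\int g+e^{-d})$ whenever $g$ is a translate of $g_0$, or the indicator of the intersection of two balls of radius at most $3$.

An {\em observable} is a function $F$ of the uncovered set at a terminal time $\tau\le s_1$, with $|F|\le e^{d^3}$, together with a {\em center} $z$. The center is {\em alive} while no accepted point is within distance $\frac12$ of it. Let $U_s(A)$ be the conditional mean of $F$ given the uncovered set $A$ at time $s$. Put
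$$D_s(y)=U_s(A\setminus B(y))-U_s(A),\qquad \Gamma_s=a_s(D_s^2).$$
We shall need the terminal bound
\begin{equation}\label{grad}
\Gamma_\tau\le e^{-d/40},\qquad|D_\tau(y)|\le e^{-d/40}\quad\text{for }y\in A\setminus B(z,\tfrac12).
\end{equation}
Call a state {\em safe} for $F$ if, with probability at least $1-e^{-d^4}$, the process started from it satisfies $\U(2L^{-2})$ up to time $\tau$, and satisfies (\ref{grad}). Call it {\em very safe} if, with the same probability, the process stays safe up to time $\tau$.

\begin{lemm}\label{boch}
Stop the process on reaching a state which is not very safe. With probability at least $1-\exp(-e^{d/200})$, the stopped martingale $U_s$ stays within $d^{-15}\eta$ of its initial value for as long as $z$ is alive.
\end{lemm}
{\em Proof.} Subtract the backward equations for $U_s(A\setminus B(y))$ and $U_s(A)$. This shows that time evolution and acceptances outside $B(y)$ together give $D_s(y)$ the drift $\int_{B(y)}aD_s$. Discarding the nonnegative quadratic variation, we see that the drift of $\Gamma_s$ is at least
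$$\Gamma_s-\int a(y)D_s(y)^2\,a(B(y))\,dy+2\langle aD_s,\1_{B(0)}*(aD_s)\rangle .$$
Under $\U(2L^{-2})$ this is at least $-CL^{-2}\Gamma_s$, by Lemma \ref{spec} and the Schur test. All these terms are always at most $e^{5d^3}$ in size. Since $\tau L^{-2}=o(d)$, it follows that $\Gamma_s\le e^{-d/50}$ at safe states.

For $y\in A$, let $Y$ be the martingale (\ref{haz}) for $\{y\}$, normalized to start at $1$. Then $YD(y)$ has drift $Y\int_{B(y)}aD$, which is at most $Y\sqrt{2\Gamma}$ in size. Stop at $\tau$ or at the first unsafe state; until then $Y\le e^{2s_1}$. We obtain $|D_s(y)|\le e^{-d/101}$ at very safe states, for $y\in A\setminus B(z,\frac12)$.

The compensated sum of the jumps of $U_s$ caused by points outside $B(z,\frac12)$ thus has jumps at most $b=e^{-d/101}$ and predictable variation at most $v=d^2e^{-d/50}$. By Freedman's inequality \cite{Fr}, its modulus ever exceeds $x$ with probability at most $2\exp(-x^2/(2v+2bx))$. The compensator of the other jumps is at most $d^2\sqrt{2e^{-d/50}}$. \qed

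The {\em early observables} are the $a_\tau(g)$ with $\tau\le s_1$ and $|g|\le\1_{B(z,1+10r_2)}$. For these, $|D_\tau(y)|\le a(B(z,1+10r_2)\cap B(y))$. Under $\U(2L^{-2})$ this is at most $e^{o(d)}$ everywhere and at most $e^{-d/33}$ off $B(z,\frac12)$, and its $a$-integral is $e^{o(d)}$. So (\ref{grad}) holds.

We may prescribe any family of at most $\exp(e^{d^{0.99}})$ observables, and our assertions hold for each such family. We always include those with $\tau\in d^{-30}\mathbb Z\cup\{s_0,s_1\}$ and $g$ the indicator of a {\em simple} set, meaning a Boolean combination of at most three balls or half-spaces.

Observables are grouped in {\em stages}. An early observable has stage $\lceil d^{10}\tau\rceil$. The late stages, defined in Section \ref{late}, follow the early ones and have terminal time $s_0$. There are at most $d^{13}$ stages in all. A state is {\em $(n,x)$-regular} if it satisfies $\U(x)$, and $|U_s-\E F|\le x\eta$ for all $F$ of stage at most $n$ with $\tau\ge s$ and alive center. The initial state is $(n,0)$-regular. Consider the following assertion.
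\begin{quote}
$(C_n)$ For $0\le x\le L^{-2}-3nd^{-15}$, the process started from any $(n,x)$-regular state stays $(n,x+d^{-15})$-regular up to the last terminal time of stage $n$, except with probability $e^{-d^{50}}$.
\end{quote}

\begin{prop}\label{earlyprop}
$(C_n)$ holds for all early stages, and $|\varphi(s)-1|\le d^{-25}$ for $s\le s_1$.
\end{prop}
{\em Proof.} Assume both statements up to stage $n-1$. Over one stage $a_s$ increases by a factor of at most $\exp(d^{-10})$. Two applications of $(C_{n-1})$ therefore show that $(n,x+d^{-15})$-regular states are very safe. By Lemma \ref{boch}, it is negligibly likely that regularity is first lost through an observable.

It remains to control $\U$. Let $k=d^{70}$. For points $y_1,\dots,y_k$, let $J$ be the set of those $i$ for which $y_i$ is more than $r_1$ from all earlier points. For $g$ as in $\U$, put
$$Y_s=\int e^{s_1(k-\#J)}\prod_{i\in J}a_s(y_i)\prod_{i\le k}g(y_i)\,dy_i .$$
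Since $ke^{s_1}r_1^d\|g\|_\infty\le L^{-d}$, we have $a_s(g)^k\le Y_s\le(a_s(g)+L^{-d})^k$. At a regular state, every uncovered $y$ has $a_s(B(y))\ge\varphi(s)-d^{-29}$, by comparison with the conditional mean at the next time in $d^{-30}\mathbb Z$. Also $a_s(B(y_i)\cap B(y_{i'}))\le d^{-1000}$ for distinct $i,i'\in J$. Hence the drift of $Y_s$ is at most $k(|1-\varphi|+2d^{-29})Y_s$.

Now $\varphi'=\varphi-\E[a(0)a(B(0))]$, so $|\varphi-1|\le Cd^{-10}$ during stage $n$. The drift rate of $Y_s$ therefore integrates to at most $kd^{-19}$. By the maximal inequality, $g$ causes a loss of regularity with probability at most $\exp(-kd^{-15}/3)$. A union bound proves $(C_n)$.

Finally, $(C_n)$ and monotonicity give $a_s(B(0))=\varphi+O(d^{-29})$ on $\{0\in A_{e^s}\}$, outside a negligible event. So $\varphi'=\varphi(1-\varphi+O(d^{-29}))$, and $|\varphi-1|\le d^{-25}$. \qed

\begin{lemm}\label{comp}
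Let $k\le d^{31}$, and let $0\le\chi\le\phi\le1$ be functions of the rounded configuration in $\bigcup_{i\le k}B(z_i,1+9r_2)$. Suppose that $\phi$ is decreasing, and vanishes if some point is within $\frac23$ of some $z_i$. Then
$$|\E\chi(X_{t_0})-\E\chi(\Pi_{\rho_0})|\le\sqrt\eta\,\E\phi(\Pi_{\rho_0})+e^{-d^{40}}.$$
\end{lemm}
{\em Proof.} Let $\alpha_s$ be the union of $X_{e^s}$ and an independent $\Pi_{\rho_0-\rho(e^s)}$. Then
$$\frac{d}{ds}\E\chi(\alpha_s)=\E\int(a_s(w)-\varphi(s))\,(\chi(\alpha_s\cup\{w\})-\chi(\alpha_s))\,dw .$$
We may discard configurations with more than $e^{d^{0.95}}$ points in the region. For each remaining rounded configuration $\alpha$, the function $(\chi(\alpha\cup\{\cdot\})-\chi(\alpha))/\phi(\alpha)$ is a sum of $k$ admissible functions $g$. For fixed $s$, include all of them in the family. By Proposition \ref{earlyprop}, the derivative is at most $k\eta\E\phi(\alpha_s)+e^{-d^{45}}$ in size. Apply this first to $\phi$ and then to $\chi$. \qed

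Since rounding is dominated by a small change of radius, parts (a) and (b) of Lemma \ref{holes} carry over to $X_{t_0}$ for $|R-1|\le5\iota$, up to a constant factor.

From now on $A=A_{t_0}$. Partition $A$ into {\em cells} $b$, each with a base point $x_b\in b$, as follows. Every hole is a cell. The remainder is divided into {\em rough cells}, namely the Voronoi cells of a maximal $r_1$-separated subset. There are at most $e^{d^3}$ cells, and $e^{s_1}|b|\le L^{-9d}$ for each. Two cells are {\em adjacent} if their distance is less than $1$. The {\em zone} $Z(b)$ is the set of cells within distance $r_2$ of $b$; for a hole it is $\{b\}$. A packing has at most one point in a zone.

A {\em pattern} is a finite set of space-time points with times after $t_0$. Given a pattern, a set is {\em $j$-live} if, for some $i\le j$, it receives an arrival in window $i$ which is covered by no pattern point with time at most $w_i$. Let $\psi_z$ be the probability, given $A$, that $A\cap B(z,r_3)$ is $j$-live for an independent Poisson pattern of intensity $dx\,d\rho(t)$. Let $m_j$ be the mean of $r_3^{-d}\psi_z$ when $X_{t_0}$ is replaced by $\Pi_{\rho_0}$. Put $\bar p_b=e^{-d^4}+\inf\{\psi_z:b\subset B(z,r_3)\}$.

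\begin{lemm}\label{frozen}
Outside an event ${\cal B}$ of probability at most $e^{-d^{29}}$, the following hold. Each zone has at most $d^{30}$ cells. For every $j$ with $\rho(w_j)\le dL$, we have $\bar p_b\le e^{-2\Delta}$ for all $b$, and with $R=1+20r_2$, for all $x,y$,
$$\sum_{b\subset B(x,R)\cap B(y,R)}\bar p_b\le e^{d^{0.9}}m_j\,|B(x,R+r_3)\cap B(y,R+r_3)|+e^{-d}.$$
\end{lemm}
{\em Proof.} The first claim follows from Lemma \ref{holes}(b). A cell receives an arrival in a window starting before $e^{s_1}$ with probability at most $L^{-8d}$. By then the pattern has intensity $5\Delta+o(1)$. A cell meets at most $(CL^{1.5})^d$ small cubes, so by Lemma \ref{cubes} it is by then entirely covered, except with probability $e^{-3\Delta}$. Summing over a zone bounds $\bar p_b$.

For the last claim let $k=d^{31}$, let $\Sigma$ be the sum, and let $E$ be the larger lens. Then $(\Sigma-e^{-\Delta})_+^k$ is at most the sum of $\prod\bar p_{b_i}$ over $k$-tuples of cells more than $r_2$ apart. Up to a negligible error, this is at most $(r_3-2r_1)^{-dk}\int\prod\psi_{z_i}\,dz_i$, taken over $z_i\in E$ at least $r_2/2$ apart. By Lemma \ref{comp} we may estimate its mean for $\Pi_{\rho_0}$.

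Delete the Poisson points lying within $1+r_3$ of two different $z_i$. This increases the $\psi_{z_i}$ and makes them independent. By (\ref{lens}) the mean number deleted is $o(1/k)$, so $\E\prod\psi_{z_i}\le2(r_3^dm_j)^k$. Since $(1-2r_1/r_3)^{-d}\le e^{d^{0.85}}$, Markov's inequality and a union bound finish the proof. \qed

\section{Decoupling of the cells}\label{late}

In this section we condition on $A$. Let $\pi$ be the conditional intensity measure, in space-time, of the points accepted after $t_0$.

A {\em stream} is a unit rate Poisson process on $A\times(t_0,T]$. We use finite trees of streams, in which two streams agree up to a fixed branching time and are independent afterwards. A {\em copy} is RSA driven by a stream, except that in some {\em special} cells the arrivals are deleted (the cell is {\em blocked}) or are supplemented by points independent of the streams. A copy with no special cells is {\em pure}.

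The {\em late observables} with center $z$ are the following functions of $A$. In (O1) and (O2), $I$ is a bin.
\begin{enumerate}
\item[(O1)] The integral $\int g(x)\,\pi(dx\times I)$, for $|g|\le\1_{B(z,1+10r_2)}$; also the $\pi(\cdot\times I)$-measure and the $a_{s_0}$-measure of the rough cells inside that ball.
\item[(O2)] The mean total {\em reach} to $z$ of the points accepted in holes during $I$. The reach of a point accepted at time $t$ in the hole $b$ is the supremum of $(t/u)^\vartheta$ over arrivals $(x,u)$ with $u\ge t$ and $x\in b\cap A_{t-}\cap B(z)$, or $0$ if there are none.
\item[(O3)] The mean number of undecided arrivals of window $j$ in $B(z,1+10r_1)$ having no earlier undecided arrival of that window within distance $r_2$.
\item[(O4)] The value $\nu(B(z,1-1/d)\times H)$. Here $H\subset(t_0,w_j]$ is an interval between grid times, and two pure copies branch at a time not after the start of $H$. The measure $\nu$ is the intensity of those points accepted in the second copy which are not within $r_2$ of a point accepted by time $w_j$ in the first.
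\end{enumerate}
The first late stage consists of the $a_{s_0}$-measures in (O1). Then, for $j=0,1,\dots$, there is one stage for (O3) and (O4), followed by one stage of (O1) and (O2) for each bin of window $j$. We call $A$ {\em good} up to a stage if $\U(L^{-2})$ holds, ${\cal B}$ fails, and $|F-\E F|\le\eta$ for all observables up to that stage with terminal time $s_0$ and alive center.

We record the unconditional means. The first quantity in (O1) has mean $\rho(I)\int g$. The other two have means at most $e^{-d}$, by Lemma \ref{holes}(a). The mean of (O3) is at most $e^{-ck_*}$, by Lemma \ref{depth}. In (O2), $t|b\cap A_{t-}|\le d^5$ outside a negligible event. By (\ref{union}), the expected integral of a reach over $z$ is then at most $C\int_1^\infty\vartheta v^{-\vartheta-1}(d^5v)^{\vartheta/2}dv\le C$. So (O2) has mean at most $C\rho(I)+e^{-d}$.

Fix a bin, ending at the {\em horizon} $t$ and lying in window $j$. Assume that $A$ is good up to the stage preceding this bin. Assume also that, for the grid times $u$ and the observables (O4) of the preceding stages,
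\begin{gather}
\rho(u)\le\rho^*+Cd,\label{H1}\\
\E\nu(B(0)\times H)\ge dL^{-0.07}\quad\text{whenever }\rho(H)\ge\delta d.\label{H2}
\end{gather}
These two hypotheses are verified in Section \ref{final}. Since $A_u$ decreases, (O1) with $g\ge0$ and (O2) are at most four times as large on a bin as on the previous bin. They are exponentially small on the first bin. So upper bounds are available on the present bin as well. Put
$$\Lambda=\exp(\sqrt d\,L^{-0.8}),\qquad \eps_*=\exp(-\sqrt d\,L^{0.6}),\qquad \kappa=\exp(-dL^{-0.08}).$$

\begin{lemm}\label{erode}
Let $b$ be a hole, $D_b=B(x_b,1-1/d)$ and $\zeta=\exp(-L^{1.8}/20)$. Remove from $V\subset b$ the points covered by a Poisson pattern of intensity $\nu\le\pi$. There are independent Poisson variables $J_I$, with means $(\nu(D_b\times I)-\zeta)_+$, such that the remaining volume is multiplied by at most $\zeta^{J_I}$ during the bin $I$. If $\nu$ gives $D_b$ total mass at least $\frac14dL^{-0.07}$, then an independent stream has an arrival in the remaining set with probability at most $\kappa$.
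\end{lemm}
{\em Proof.} By (\ref{lune}) and goodness, $\pi((D_b\setminus B(x))\times I)\le\zeta^2$ for $x\in b$. So for any $V\subset b$, the points $w\in D_b$ with $|V\setminus B(w)|>\zeta|V|$ have mass at most $\zeta$ in each bin. Exposing the points of a bin in uniformly random order gives the first claim. In the second, $\sum J_I\ge\frac18dL^{-0.07}$ except with probability $\exp(-cdL^{-0.07})$, and then $T\zeta^{\sum J_I}\le e^{-d}$. \qed

The {\em variable} of a cell and a window, in a given copy, is the list of its active arrivals up to time $t$, with their marks. A {\em diagram} $\D$ consists of a set $S$ of cells, some cells more than $r_2$ apart called {\em sites}, whose zones lie in $S$, and a test. Each site $b^*$ comes with
\begin{itemize}
\item its {\em own arrivals} in $b^*$, taken from a stream or a supplement;
\item one copy, or two copies on the same stream, in which $Z(b^*)$ is blocked and all special cells lie in $S$;
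\item a set of {\em true cells}, adjacent to $b^*$ and outside $S$, and an initial segment of {\em true windows}.
\end{itemize}
In true cells and true windows, the pattern of the site consists of the arrivals marked {\em in} in all its copies. Elsewhere the pattern is {\em ideal}, that is, Poisson with intensity $\pi$ and independent of everything else. The {\em head} of the site is its first own arrival not covered by an earlier pattern point. The {\em level} of $\D$ is the index of the last window which is true for some site.

The test is $h\prod\max(\phi_{b^*},e^{-d^5})$, with one factor for each site. There are four kinds of site.
\begin{itemize}
\item At a {\em plain} site, $\phi_{b^*}$ is the indicator of being $i$-live, for some specified $i$.
\item A {\em twin} is a plain site with an extra copy on a second stream. This copy supplies a second pattern, restricted to an interval $H$, whose ideal intensity is the corresponding $\nu$ of (O4). The factor $\phi_{b^*}$ also requires an arrival of the second stream in $b^*$, later than $H$, which this pattern does not cover.
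\item At a {\em root}, of which there is at most one, $\phi_{b^*}\in[0,1]$ is any function of the own arrivals and of the pattern within distance $1$ of $b^*$ which decreases in the pattern.
\item A {\em sharp} site is a hole, with $\phi_{b^*}$ as for a plain site. It is {\em flagged} if one of its true variables contains an undecided arrival or differs between its two copies.
\end{itemize}
The factor $h>0$ is a function of the own arrivals, patterns and flags of the sharp sites. Changing these data at one site changes $h$ by a factor of at most $\Lambda^5$. We impose three geometric conditions. Each sharp site is at distance at least $0.9$ from the other cells of $S$. A ball of radius $3$ contains at most $C$ sharp sites. The true cells of a site $b^*$ which is not sharp are not adjacent to $S\setminus Z(b^*)$.

Write $Z(\D)$ for the mean of the test, and $Z_0(\D)$ for its mean with all patterns ideal and no flags. Let $u_b$ be the probability that $b$ has an undecided arrival by time $t$ in a pure copy. Set
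$$W(\D)=Z_0(\D)\exp\Big(\Lambda^{C_0}\sum u_b\Big),$$
where the sum is over sites and their true cells, and $C_0$ is a large constant.

We use two operations. To {\em spoil} a sharp site is to replace $h$ by its supremum over the data of that site, making the site plain. This increases the test by a factor between $1$ and $\Lambda^5$. At a site which is not sharp, we may make true variables ideal. The old value of $Z$ is then at most $e^x$ times the new, where $x$ is the mean number of ideal points introduced.

Let $M_j=e^{d^{0.6}}d^{100(J-j)}$, where $w_J=T$. Then $M_j\le M:=e^{d^{0.62}}$ for all $j\geq-1$.

\begin{prop}\label{dec}
(i) If $\D$ has level at most $j$ and $\#S\le M_j$, then $Z(\D)\le2W(\D)$.

(ii) Let $\phi$ be a root factor at a cell $b^*$, and let $\chi$ be any function of the same data with $0\le\chi\le\phi$. Evaluate $\chi$ on the points accepted up to time $t$ in a copy in which only $Z(b^*)$ is blocked. Its mean differs from its ideal mean $\E_0\chi$ by at most $\eps_*(\E_0\phi+e^{-d^5})$.
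\end{prop}

For a hole $b^*$, the copy in (ii) agrees with the pure copy until the head arrives, and the head is then the point of $b^*$ accepted in the pure copy. Thus (ii) describes RSA itself.

We prove the proposition by induction on $j$, there being nothing to prove when no window is true. Assume it for $j-1$, with horizon $w_j$. Let $p_b$ be $e^{-d^4}$ plus the ideal probability that $b$ is $j$-live.

If $b$ has an active arrival in some copy, then nothing was accepted in $Z(b)$ before that window, so blocking $Z(b)$ changes nothing until then. Hence $b$ passes a plain test whose true windows precede $j$. In particular, this has probability at most $Cp_b$, and $\pi(b\times(t_0,t])\le Cp_b$.

\begin{lemm}\label{weights}
(a) Let $x\in A$, and let $E\subset B(x,1+10r_2)$ be simple. The sum of $p_b$ over holes $b\subset E$ is at most $e^{3\ell}(|E|+\eta)$. Its sum over rough cells within distance $1+r_2$ of $x$ is at most $e^{-cd}$.

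(b) Every $p_b$ is at most $e^{-\Delta}$. For $R=1+20r_2$, the sum of $p_b$ over $b\subset B(x,R)\cap B(y,R)$ is at most $e^{o(d)}$ for all $x,y$, and at most $e^{-d/33}$ if $\|x-y\|\ge\frac12$.
\end{lemm}
{\em Proof.} The uncovered part of $b$ decreases with time. So $p_b-e^{-d^4}$ is at most $e^{2\ell}$ times the sum of $t_0|b|$ and the ideal probability of a head by time $w_j$. By part (ii) for $j-1$, this probability is at most $2\pi(Z(b)\times(t_0,w_j])+e^{-d^4}$. Goodness gives (a).

Interpolate linearly between the Poisson intensities $\pi$ and $dx\,d\rho$, and argue as in Lemma \ref{comp}, including the resulting functions $g$ in (O1). This shows that $\psi_z$ changes by a factor of at most $2$, up to rounding, when its pattern is made ideal. Hence $p_b\le3\bar p_b$. Conversely, bound $\psi_z$ by twice the sum of $p_b$ over cells meeting $B(z,r_3)$, and average over $z$ and $A$. Here we use that $A$ is good with probability at least $1-e^{-d^{10}}$, which is part of the induction in Section \ref{final}. By (a) and Lemma \ref{comp} we get $m_j\le e^{o(d)}$. Now (b) follows from Lemma \ref{frozen} and (\ref{lens}). \qed

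By (O3) and Lemma \ref{weights}(a), each site contributes at most $\eps_*^2$ to the exponent in $W$.

For two copies, a {\em discrepancy} is a point accepted in just one of them. The head of a cell for this pair is its first arrival not covered by an earlier point accepted in both.

\begin{lemm}\label{trail}
Let two copies have the same input outside a set $S_0$ of cells. Suppose that $b_1\notin S_0$ has different variables in them in window $i$. Then there is a {\em trail} of distinct cells $b_1,\dots,b_k\notin S_0$ with these properties.

Consecutive cells are adjacent, $b_k$ is adjacent to a cell of $S_0$, and each cell has an active arrival in one of the copies. After a {\em first part} of at most $k_*+1$ cells comes a {\em second part}, whose cells contain discrepancies before $w_i$. In the second part, the head of each cell but the last is covered by an earlier discrepancy in the next cell. No zone contains more than four cells of the trail.
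\end{lemm}
{\em Proof.} Call a cell a target if it lies in $S_0$ or contains a discrepancy before $w_i$. Within graph distance $k_*$ of an arrival in $b_1$ there is an arrival active in only one copy. It lies in $S_0$ or is covered by a discrepancy before $w_i$. As first part, take a shortest chain of cells with active arrivals leading from $b_1$ to a target, omitting the target.

The head of a target outside $S_0$ is not accepted in both copies, for then the cell could hold no discrepancy. So it is covered by an earlier discrepancy, necessarily in another cell. Pass to that cell, and continue until $S_0$ is reached. The head times decrease. A zone contains at most two cells of a shortest chain, and at most two discrepancies. \qed

We next describe how to {\em attach} to a diagram a trail which avoids $S$ and starts at a true cell of a site $b^*$. Put $x_0=x_{b^*}$ and $x_i=x_{b_i}$. Label each cell of the second part by the bin $I_i$ of its head. Let $S_i$ consist of $S$ and the zones of the sites created before step $i$. If $b_i\in S_i$, call step $i$ {\em free}. Otherwise make $b_i$ a new site. Call the step {\em regular} if it is not free, $b_i$ is a hole, and
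\begin{equation}\label{reg}
\|x_i-x_b\|^2\ge\|x_{i-1}-x_b\|^2+0.9\quad\text{for all }b\in S_i\text{ with }\|x_{i-1}-x_b\|\le10 .
\end{equation}

If steps $i-100,\dots,i$ are regular and lie in the second part, the new site is sharp, and uses both copies with $b_i$ blocked. We then multiply $h$ by
$$\Lambda^{-2}+\1\{\text{the head of }b_i\text{ lies in }I_i\text{ and the link holds}\}.$$
The {\em link} is required only if $b_{i-1}$ was also created sharp. It says that the head of $b_{i-1}$ is covered by an own arrival of $b_i$ whose position is uncovered at the head time of $b_i$, and whose time lies between that time and the end of $I_{i-1}$. A flag at $b_i$ sets the indicator to $1$, and a flag at $b_{i-1}$ waives the link.

All other new sites are plain, and use a copy in which the cell has an active arrival, with its zone blocked. Every step which creates no sharp site spoils the sharp sites within distance $3$. So does any further special cell that we add to $S$. New sites are tested for being $j$-live, and unless stated otherwise their true windows are those before $j$. Finally, we make cells ideal as the third geometric condition requires. By (\ref{lens}) and Lemma \ref{weights}(a), this costs in all a factor of at most $\exp(M^2e^{-d^{0.7}})\le2$.

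After $100$ regular steps a trail is at distance at least $8$ from all cells placed before those steps. So the geometric conditions are preserved. Moreover, the only cells of $S$ near an unspoiled sharp site are holes of its own trail, and these contain no point accepted in both copies. Unless flagged, such a site therefore has the same head as in Lemma \ref{trail}. Consequently, whenever the trail occurs, its new tests are passed.

A {\em route} is a possible trail, together with its labels and choices of copies. Its {\em weight} is the ideal mean of the new factors before spoiling, multiplied by $2$ for each new site and by $\Lambda^C$ for each step creating no sharp site. It bounds the factor by which attachment multiplies $W$.

A free step enters the zone of a rough new site, and there will be at most ten such steps for each such site. So we may give each free step a further factor $\kappa$, and each rough new site a factor $\kappa^{-10}$. Step 2 below introduces one more kind of free step, also of weight $\Lambda^C\kappa$.

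\begin{lemm}\label{routes}
Consider a stretch of $k$ consecutive steps, in a route of at most $d^5$ steps. Uniformly in the earlier steps and the data of their sites:

(a) Its total weight is at most $\exp(kd^{0.51})$. If its labels lie in an interval $H$, its total weight is also at most $4^{-k}e^{C\rho(H)+o(d)}$. Both bounds gain a factor $e^{-cd}$ if some step must be neither regular nor free.

(b) Let $R\in\{d^{0.01},d^{0.1}\}$ and $k=\lceil R^3\rceil$. The stretches ending within $\sqrt R$ of a given point have total weight at most $\exp(-cdL^{0.9})$.
\end{lemm}
{\em Proof.} By Lemma \ref{weights}(a), the total weight of one step is at most $\exp(d^{0.51})$, and at most $\Lambda^C$ if it starts from a hole. By the same lemma and (\ref{cap}), the steps which are neither regular nor free have total weight at most $e^{-cd}$. The free steps have total weight at most $\kappa^{1/2}$.

Consider a step from one sharp site to the next, and let $z$ be the position of the head of the former. Write $u_I$ for the right endpoint of the bin $I$. The link implies that the reach of the new head to $z$ is at least $c(u_{I_i}/u_{I_{i-1}})^\vartheta$. By part (ii) of Proposition \ref{dec} and (O2), the total ideal mean reach of heads in $I$ is at most $C\rho(I)+d^{-20}$. Put $\Theta(I)=u_I^\vartheta e^{C_1\rho(u_I)}$. The total weight of the step, with the extra factor $\Theta(I_i)/\Theta(I_{i-1})$, is at most
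$$C\sum_{I\le I_{i-1}}(\rho(I)+d^{-20})\,e^{-C_1(\rho(u_{I_{i-1}})-\rho(u_I))}+o(1)\le\tfrac18$$
if $C_1$ is large.

For every other step the ratio of the $\Theta$'s is at most $1$. Group each step which is not regular with the next $102$ steps. Such a group has weight at most $\kappa^{1/3}$. Outside the groups, all but $k_*+C$ steps join two sharp sites. Since $k_*\log\Lambda$ and $\vartheta\log T$ are $o(d)$, summing over the $2^k$ choices of the irregular steps gives (a).

For (b), take the given point to be $0$. Put $\beta=L^{-0.1}$ and $G(x)=(1+\min(\|x\|,R)^2)^{-\beta d}$. A step from $x$ to $x+w$ multiplies $G$ by at most $3^{\beta d}$. This is outweighed by the smallness of the free steps, the rough cells, the steps with $\|w\|<0.97$, and the term $\eta$ in Lemma \ref{weights}(a).

Consider the other steps, with $\|x\|\le R+2$. If $\langle w,x\rangle\ge-0.2$, the squared norm grows by at least $\frac12$. If $\langle w,x\rangle=-\sigma<-0.2$, then $G$ grows by a factor of at most $\exp(C\beta d\sigma/\|x\|^2)$, while (\ref{cap}) supplies the factor $\exp(-cd\sigma^2/\|x\|^2)$. Hence the weighted sum of $G(x+w)$ over one step is at most
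$$\exp(d^{0.52})\,\big(e^{-c\beta d/R^2}G(x)+\min G\big).$$
After $k$ steps the sum is at most $e^{o(d)}R^{-2\beta d}$, whereas $G\ge(1+R)^{-\beta d}$ on $B(0,\sqrt R)$. \qed

{\em Proof of Proposition \ref{dec}.} We first show, for diagrams of level at most $j$ with $\#S\le M_{j-1}/2$, that
\begin{equation}\label{red}
Z(\D)\le(1+e^{-cd})W(\D)+\sum_\alpha\lambda_\alpha Z(\D_\alpha),\qquad\sum_\alpha\lambda_\alpha W(\D_\alpha)\le e^{-cd}W(\D).
\end{equation}
Here the $\lambda_\alpha$ are nonnegative, and the sums may be integrals. Each $\D_\alpha$ has at most $d^{40}$ more cells in $S$, and {\em window $j$ is not true for any of its new sites}. By (\ref{H1}), routes have total weight at most $e^{C\Delta}$. If a trail has more than $d^5$ cells, we attach only its first $d^5$. By Lemma \ref{routes}(a), such terms are negligible even after a free summation over one more cell.

{\em Step 1: blocking $S$.} Block all of $S$ in every copy. If this changes a true variable of a site $b^*$, Lemma \ref{trail} gives a trail which avoids $S$ and ends adjacent to $S\setminus Z(b^*)$. Attach it to $\D$.

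Routes with at least $d^{0.03}$ steps are controlled by Lemma \ref{routes}(b). A shorter route cannot consist of regular steps only. Indeed, (\ref{reg}) rules out adjacency to $S$ after two steps. A route of one step is possible only if $b^*$ is sharp, and then it is ruled out by (\ref{reg}) and the distance $0.9$. The first irregular step is not free, so Lemma \ref{routes}(a) gives total weight $e^{-cd}$. From now on, $S$ is blocked in all copies.

{\em Step 2: decoupling one cell.} We treat the true cells $b$ one at a time, by this step and the next. Let $\xi$ be the collection of all true variables at $b$, and write the test as $f(\xi,{\cal R})$, where ${\cal R}$ denotes all other data. Let $\xi^u$ be computed from streams which agree with the given ones until time $u$ and are independent of them afterwards. Thus $\xi^t=\xi$, and $\xi^{t_0}$ is independent of ${\cal R}$.

By the perturbation formula, the derivative of $\E f(\xi^u,{\cal R})$ in $u$ is a sum, over the branches of the tree at time $u$, of
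$$\int\E\big[f(\xi^u_y,{\cal R}_y)-f(\xi^u_y,{\cal R})-f(\xi^u,{\cal R}_y)+f(\xi^u,{\cal R})\big]\,dy .$$
The subscript denotes insertion of the arrival $(y,u)$. The integrand vanishes unless the insertion changes both $\xi^u$ and a true variable at some cell $b'\ne b$. It is at most $\Lambda^C(f(\emptyset,{\cal R})+f(\emptyset,{\cal R}_y))$ in size. Call the cell of $y$ the {\em source}; it is not in $S$.

We convert the integral over the source into a plain test. Let $w$ be the start of the window containing $u$, and let $V$ be the part of the source uncovered at time $w$ in at least one copy. Put $K=\exp(d^{0.7})$. Then $w|V|\le K$ except with probability $2Me^{-K/4M}$. This exception is negligible because the test is at most $e^{d^6M}Z_0$. Supplement the source, at time $u$, by a Poisson sample of intensity $w/K$. Only its points in $V$ have any effect. On the event that it has exactly one such point, it reproduces the insertion. So the integral is at most $eK/w$ times the mean of the above bound, taken with the sample in place of $y$. Integration over $u$ and summation over branches then cost a factor $e^{o(d)}$.

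Lemma \ref{trail} gives a trail from $b$ and a trail from $b'$, on streams which branch no later than $u$. Append the source to both. Attach the trail from $b$, treating the source as a plain site whose own arrivals are the sample. Its ideal mean is at most its value of $p$.

Let $H$ be the shortest interval of grid times which starts at the first grid time after $u$ and has $\rho(H)\ge\delta d$. Call a cell of this trail {\em late} if its head (in the second part) or the start of its window (in the first part) is later than $H$. If $H$ does not end by $w_j$, no cell is late. The other cells, including the source, are {\em early}. They form a final segment of the trail, starting at an index $m$ over which we sum. By Lemma \ref{routes}(a), this segment has total weight $e^{o(d)}$.

Now attach the trail from $b'$, stopping just before it first visits an early cell. If it visits a late hole of the other trail, spoil that site and make it a twin. Its first copy comes from the trail from $b'$, its second copy from the trail from $b$, and its interval is $H$. The twin test is passed. By (\ref{H2}), goodness and Lemma \ref{erode}, its ideal mean is at most $\kappa$ times the value of $p$ for that hole. This is the other kind of free step announced above.

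There are three cases. If the second attached trail has at least $d^{0.03}$ steps, apply Lemma \ref{routes}(b) to its end, which is adjacent to the first trail. If not, some early cell lies within $3d^{0.03}$ of $S$. If also $m\ge d^{0.3}$, apply Lemma \ref{routes}(b) with $R=d^{0.1}$ to the steps leading to that cell. In both cases the total weight is at most $\exp(C\Delta-cdL^{0.9})$.

In the remaining case the total weight is $e^{o(d)}$, and it suffices to find a step which is neither regular nor free. Suppose there is none. Then the trail from $b$ is entirely regular. Its cells are at squared distance at least $0.9$ from $S$, and only its first cell is adjacent to $S$. Hence $b'$ is not on it. The trail from $b'$ is then regular up to and including its first cell adjacent to the trail from $b$. This last step contradicts (\ref{reg}). So the total weight, summed over $b$, is at most $e^{-cd}$.

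{\em Step 3: making the cell ideal.} Now $\xi$ is independent of the other data. Replacing it by ideal data costs a factor of at most $1+\Lambda^C\tau_b$, where $\tau_b$ is the total variation distance between the two laws of patterns and flags.

If $b$ is true for several sites, these are sharp. Then $\tau_b\le Cp_b$, and the sum of $p_b$ over all such cells is at most $e^{-cd}$ by Lemma \ref{weights}(b).

Otherwise compare $\xi$ with the accepted points of the pure copy. At a twin, first discard the second pattern's point if it is not of the kind counted by $\nu$; this only increases the test. At most one point then remains, so the distance to the Poisson law is at most $Cp_b^2$. Undecided arrivals contribute at most $2u_b$, which is what the exponent in $W$ pays for.

Finally, the copy with $S$ blocked differs from the pure one only if some cell of $S$ has an active arrival in the latter. This has probability at most $CMe^{-\Delta}$. The number of active arrivals within distance $2$ of a site has second moment at most $C^d$. Indeed, its conditional mean in a window is at most $Ce^\ell$ times the compensator, up to the start of that window, of the number of acceptances there, and that number is at most $5^d$. (In the first window, use $\U$.) By Cauchy--Schwarz, blocking contributes at most $e^{-d}$ to $\sum_b\tau_b$.

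When all cells have been treated, the mean of the test is $Z_0(\D)$. This proves (\ref{red}).

{\em Step 4: iteration.} Let $\#S\le M_j$. Apply (\ref{red}) repeatedly, $d^3M_j$ times. The diagrams produced have $\#S\le M_{j-1}/2$. In each of the last ones, window $j$ is true for at most $M_j$ sites. Spoil these sites and make window $j$ ideal.

A given uncovered arrival escapes the new ideal points with probability at least $e^{-d^2}$. For a root, the probability that no new point is adjacent to it is at least $e^{-M_j}$. So the cost is a factor of at most $e^{4d^2M_j}$. The resulting diagrams have level $j-1$, so the induction hypothesis applies to them. Their total contribution is at most $\exp(4d^2M_j-cd^4M_j)W(\D)$. This proves (i).

For (ii), bound $\chi$ above and below by functions of the variables: when an undecided arrival is present, replace $\chi$ by $\phi$ and by $0$ respectively. Steps 2 and 3 bound the absolute change at each replacement in terms of the diagram with root factor $\phi$. By (i), these errors sum to at most $\eps_*(\E_0\phi+e^{-d^5})$. \qed

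\begin{lemm}\label{lategrad}
A late observable satisfies (\ref{grad}) if $A$ is good, and (\ref{H1}) and (\ref{H2}) hold, up to the preceding stage.
\end{lemm}
{\em Proof.} For $y\in A$, removing $B(y)$ changes which points lie in holes only within distance $1+3r_2$ of $y$. So the first late stage is handled like the early ones.

For the other stages, couple the two processes by supplementing the cell of $y$ with the arrival $(y,t_0)$. A term in the count defining the observable can change only if its cell is within $1+3r_2$ of $y$, or is adjacent to a cell containing a discrepancy, or is within $r_2$ of a cell whose variable changes. Apply the proof of Lemma \ref{trail}. The total change is at most $Cd^{30}$ times the number of trails which start within $1+12r_2$ of $z$ and end within $1+4r_2$ of $y$.

Attach such a trail to the empty diagram, treating its first step as irregular, and then add the cell of $y$ to $S$. For (O1) and (O2), take all windows up to the horizon to be true, and use Proposition \ref{dec} for the present window. Its part (ii) extends Lemma \ref{routes} to labels in that window. For (O3) and (O4), only the earlier windows are needed. Thus $|D_\tau(y)|$ is at most $e^{o(d)}$ times the total weight of these routes, up to a negligible term. By Lemma \ref{weights}(b), their first step has weight $e^{o(d)}$.

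Routes with at least $d^{0.03}+1$ steps contribute at most $\exp(-cdL^{0.9})$ for each $y$, and at most $e^{C\Delta}$ after integration against $a(y)\,dy$. Shorter routes contribute $e^{o(d)}$ in both senses. If $\|y-z\|\ge\frac12$, consider the first site of a short route within $1+9r_2$ of $y$. The preceding cell, or $z$ if there is none, is at distance at least $\frac12$ from $y$. By Lemma \ref{weights}(b), the short routes then contribute at most $e^{-d/33+o(d)}$. Since $a(B(z,\frac12))\le2^{2-d}$, (\ref{grad}) follows. \qed

\section{Saturation, proofs of the theorems}\label{final}

For late stages we modify $(C_n)$ in two ways. The exceptional probability becomes $e^{-d^{10}}$. Also, $(n,x)$-regularity now includes the condition that ${\cal B}$ has conditional probability at most $\exp(-d^{29}+xd^{26})$.

The proof of Proposition \ref{earlyprop} again deduces $(C_n)$ from $(C_{n-1})$. The maximal inequality handles the new condition, and Lemma \ref{lategrad} supplies (\ref{grad}), because a regular state at time $s_0$ is good. To complete the induction we must establish (\ref{H1}) and (\ref{H2}) as it advances.

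So assume that $(C_n)$ holds up to the stage of the bin ending at $t$. Then $A$ is good up to that stage except with probability $e^{-d^{10}}$, and Proposition \ref{dec} holds with horizon $t$. In what follows, sums over holes are averaged over $A$ and taken per unit volume.

For a hole of $A$, let $V_u$ be the part not covered by the ideal pattern at time $u$. Let $h_t(v)$ be the sum over holes of $P[V_t\ne\emptyset,\ |V_t|\ge v]$. We claim that
\begin{equation}\label{ident}
(1-e^{-cd})\,n_{\rho(t)}(1+\iota,v)-e^{-d}\le h_t(v)\le(1+e^{-cd})\,n_{\rho(t)}(1-\iota,v)+e^{-d}.
\end{equation}
Up to rough cubes, $h_t(v)$ counts holes left by the union of $X_{t_0}$ and a Poisson process of intensity $\pi(\cdot\times(t_0,t])$. Round this configuration and use the radii $1\pm\iota/2$. Let $\chi$ indicate that the lexicographically least point of some hole of volume at least $v$ lies in $B(z,r_3)$. Let $\phi$ indicate that the uncovered part of $B(z,r_3+r_0)$ is nonempty and has volume at least $v$.

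Interpolate from $\pi$ to its mean as in Lemma \ref{weights}, and then apply Lemma \ref{comp}. This replaces the configuration by $\Pi_{\rho(t)}$, with error $e^{-cd}\E\phi$ and a negligible additive term. Integrating $r_3^{-d}\chi$ over $z$ counts the holes. Integrating $r_3^{-d}\phi$ counts each of them, and each rough cube, at most $e^{o(d)}$ times. This proves (\ref{ident}).

If $(t-t_0)v\ge d$, a hole with $|V_t|\ge v$ has a head by time $t$ except with probability $e^{-d}$. By Proposition \ref{dec}(ii),
\begin{equation}\label{fat}
h_t(v)\le2(\rho(t)-\rho_0)+1\qquad\text{if }(t-t_0)v\ge d .
\end{equation}
Let $t_1$ be the first grid time after $\exp(\frac12dL+5\Delta)$.

\begin{lemm}\label{stop}
Bound (\ref{H1}) holds at time $t$. If $t\ge t_1$, then $\rho(t)-\rho(t_1)\le\delta d/3$.
\end{lemm}
{\em Proof.} A hole or a rough cube accepts at most one point. So for grid times $u\le t$, Proposition \ref{dec}(ii), (\ref{ident}) and Lemma \ref{holes}(d) give $\rho(T)-\rho(u)\le2n_{\rho(u)}+1$. By Lemma \ref{holes}(c), there is a constant $C_2$ such that $n_\rho\le1$ once $\rho\ge\rho^*+C_2d$. Apply this at the first grid time at which $\rho$ passes that level, if there is one. We get $\rho(t)\le\rho^*+C_2d+4$.

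Suppose the second claim fails. Choose grid times $t'<t''\le t$ with $\rho(t')=\rho(t_1)+d/L+O(1)$ and $\rho(t'')=\rho(t')+\delta d/4+O(1)$. By (\ref{ident}), Lemma \ref{holes}(e) and (\ref{fat}),
$$h_{t'}(0)\le Ch_{t_1}(v_1)+1\le C\Delta .$$
Apply Lemma \ref{erode} on $(t',t'']$, and then Proposition \ref{dec}(ii). They give $\rho(T)-\rho(t'')\le C\Delta\kappa+1$, a contradiction. \qed

\begin{lemm}\label{chaos}
If $t=w_j$, then (\ref{H2}) holds for the observables (O4) of index $j$.
\end{lemm}
{\em Proof.} For a hole $b$, put $G_b=\int_H|A_u\cap b|\,du$. Let $E_b$ be the event that $b$ accepts no point by time $t$, and let $\Sigma=\sum_b\E[G_b\1_{E_b}]$. We first show that
\begin{equation}\label{Sig}
\Sigma\ge dL^{-0.031}.
\end{equation}
Call a grid time $u\ge2t_0$ {\em rising} if $\rho(u')-\rho(u)\ge\vartheta\log(u'/u)$ for all grid times $u'\in(u,t]$. The bins starting at the other grid times after $2t_0$ are covered by disjoint intervals on which this inequality fails. Their total $\rho$-measure is thus at most $\vartheta\log T=o(\delta d)$. By Lemma \ref{stop}, the bins in $H\cap(t_0,t_1]$ which start at rising times have total $\rho$-measure at least $\delta d/2$.

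Let $u$ be rising, let $u'$ be the last grid time not after $\min(t,ue^\delta)$, and put $\lambda(u)=\min(1,\rho(u')-\rho(u))$. In the ideal model, suppose that a hole has no head by time $u$, and that $u|V_u|\le1/\delta$. Consider the sums of the variables $J_I$ of Lemma \ref{erode} over $(u,u'']$. They have means at least $\frac14(\rho(u'')-\rho(u))$. With probability at least $c\lambda(u)$, they are at least $\max(1,\frac18(\rho(u'')-\rho(u)))$ for all grid times $u''\in[u',t]$. On this event
$$|V_{u''}|\le\zeta^{1/2}(u/u'')^2|V_u|,$$
because $\vartheta\log(1/\zeta)\to\infty$. Then $\int_u^t|V_x|\,dx\le3$, so there is no head by time $t$ with conditional probability at least $e^{-3}$.

Proposition \ref{dec}(ii), with $\phi=\min(1,u|V_u|)$, transfers this estimate to RSA. The bin ending at $u$ contributes to $G_b$ at least its length times $|A_u\cap b|$. The integral $\int_{t_0}^u|A_x\cap b|\,dx$ is the compensator of a single acceptance, so it has an exponential tail. Hence omitting the terms with $u|A_u\cap b|>1/\delta$ loses at most $Ce^{-c/\delta}\Delta$. We obtain
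$$\Sigma\ge c\sum_I\rho(I)\lambda(u)-Ce^{-c/\delta}\Delta-1,$$
where $I$ runs over the bins above and $u$ is the start of $I$. Divide $(t_0,t_1]$ into $C\Delta/\delta$ blocks of logarithmic length at most $\delta/2$. A block in which these bins have $\rho$-measure $x$ contributes at least $c\min(x,x^2)$. By convexity the sum is at least $c\delta^3d^2/\Delta$, which gives (\ref{Sig}).

Now condition on the history up to the branching time. Let $\alpha_b$ be the conditional probability that $b$ accepts a point during $H$, and let $\gamma_b$ be that of $E_b$. The left side of (\ref{H2}) is at least $\Sigma'=\sum_b\E[\alpha_b\gamma_b]$. Conditionally, $G_b$ has mean $\alpha_b$ and second moment at most $2\alpha_b$. So the conditional mean of $G_b\1_{E_b}$ is at most $\min(\alpha_b,\sqrt{2\alpha_b\gamma_b})$. The intensity of holes with $\gamma_b<\frac12$ is at most $2(\rho(t)-\rho_0)\le C\Delta$. By Cauchy--Schwarz,
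$$\Sigma\le2\Sigma'+\sqrt{C\Delta\Sigma'} .$$
Together with (\ref{Sig}), this gives $\Sigma'\ge dL^{-0.07}$. \qed

This completes the induction, and the results above hold with $t=T$.

\medskip
{\em Proof of Theorems \ref{main} and \ref{kin}.} Let $n=n_{\rho(T)}$ and $v=\iota^d$. A point uncovered at radius $1+2\iota$ is the center of a ball of volume $v$ uncovered at radius $1+\iota$. So by (\ref{ident}) and Lemma \ref{holes}(d), both $h_T(0)$ and $h_T(v)$ equal $(1+O(d^{-2}))n+O(e^{-d})$. Since $(T-t_0)v\ge d$, bound (\ref{fat}) gives $n\le C\Delta$. By Lemma \ref{holes}(c) and Lemma \ref{stop},
$$\rho(T)=\rho^*+O(d).$$
By Proposition \ref{dec}(ii), the intensity of holes of $A$ which still meet $A_T$ is at most
$$h_T(0)-h_T(v)+C\eps_*(n+1)=O(d^{-2}\Delta)=o(1).$$
The intensity of rough cubes is also $o(1)$. Consider a cube of side $d$ and the largest number of points of $A_T$ in it at mutual distances at least $1$. The mean of this number is therefore $o(1)$ per unit volume.

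It remains to pass from the torus to $Q_\lambda$. The status of an arrival depends on other arrivals only through chains with decreasing times and steps shorter than $1$. Up to time $T$, the mean number of such chains of $k$ arrivals starting in a set $E$ is at most $|E|T^k/k!$. Take $k=\lfloor T^2/4\rfloor$. Then the configuration at time $T$ near a cube of side $d$, placed far from the boundary of $Q_\lambda$, has the same law as on the torus up to a negligible error. Tile $Q_\lambda$ by such cubes and let $\lambda\to\infty$.

A ball of unit diameter has normalized volume $2^{-d}$. Hence $2^d\theta_d=\rho(T)+o(1)$, which proves Theorem \ref{main}. Likewise $2^d\theta_d(\tau)=\rho(1+\tau)+o(1)$ for $1+\tau\le T$. Theorem \ref{kin} follows, because $T\le d^{7d}$ and, by Proposition \ref{earlyprop}, $\rho(e^s)=s+o(1)$ for $s\le s_1$. \qed

\end{document}
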